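\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\ind{{\mathbf 1}}
\def\Hcal{{\mathcal H}}
\def\Ccal{{\mathcal C}}
\def\bI{{\mathbf I}}
\def\ee{{\mathrm e}}
\def\eps{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}

\title{The Order of the Random Quantum $k$-SAT Threshold\\ by Combinatorial Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of random quantum $k$-SAT consists of $\alpha n$ random rank-one projectors, each acting on $k$ out of $n$ qubits. It is satisfiable if some nonzero state is annihilated by all of them. Ambainis, Kempe and Sattath \cite{AKS} proved satisfiability up to densities $\alpha$ of order $2^k/k^2$, while the known upper bounds are of order $2^k$ \cite{BMR} and $2^k/k$ \cite{Rav}. We show that $2^k/k^2$ is the true order: for large $k$, the transition takes place between $(1/\ee-o(1))2^k/k^2$ and $(\pi^2/4+o(1))2^k/k^2$. We obtain the corresponding result for regular instances. The proof of the upper bound resembles the combinatorial interpolation of Lelarge and Oulamara \cite{LO}: the projectors are exchanged one at a time for the steps of a one-dimensional random walk.

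\textbf{keywords}: quantum satisfiability, interpolation method, random walks, configuration model, quantum Lov\'asz local lemma
\end{abstract}

\section{Introduction}

We study systems of $n$ qubits subject to $\alpha n$ random constraints. Each constraint forbids one direction in the state space of $k$ qubits. When the forbidden directions are computational basis vectors, this is the random $k$-SAT problem, whose threshold is $2^k\log 2-O(1)$ for large $k$ \cite{DSS}. When they are chosen uniformly on the unit sphere, it is random quantum $k$-SAT. Up to which density can all the constraints be satisfied? How does this density compare with the classical one? In this paper we determine its order of growth in $k$. It is smaller than the classical threshold by a factor of order $k^2$.

The interpolation method of Guerra and Toninelli \cite{GT} is a standard source of upper bounds for classical random systems. It was brought to sparse graphs by Franz and Leone \cite{FL}, Panchenko and Talagrand \cite{PT}, and Bayati, Gamarnik and Tetali \cite{BGT}. Salez \cite{Salez} gave a discrete version driven by a random walk. Lelarge and Oulamara \cite{LO} used such a walk to exchange the hyperedges of a configuration model, one by one, for terms acting on independent sites. A single inequality controls each exchange, and a concentration estimate for the walk controls the end of the process. Like theirs, our proof exchanges the constraints one at a time.

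Quantum $k$-SAT was defined by Bravyi \cite{Bravyi}. Laumann, Moessner, Scardicchio and Sondhi \cite{LMSS} introduced the random ensemble and showed that its threshold is $1/2$ for $k=2$. For general $k$, satisfying product states exist only at densities $\alpha\le1$ \cite{LLMSS}. Ambainis, Kempe and Sattath \cite{AKS} went far beyond this with a quantum Lov\'asz local lemma, which gives satisfiability for $\alpha\le 2^k/(12\ee k^2)$. Sattath, Morampudi, Laumann and Moessner \cite{SMLM} extended Shearer's sharper criterion to projectors. He, Li, Sun and Zhang \cite{HLSZ} proved that this criterion is tight when the local dimension is large enough. Their result does not apply to qubits.

In the other direction, Bravyi, Moore and Russell \cite{BMR} proved unsatisfiability above about $0.573\cdot 2^k$ for large $k$. To our knowledge, the best upper bound is in a recent preprint of Ravelomanana \cite{Rav}, and it is of order $2^k/k$. Both works estimate how fast the dimension of the satisfying subspace decays as constraints are added. The order of the threshold has thus remained undetermined since the ensemble was introduced.

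Our main result is an upper bound of order $2^k/k^2$, which matches \cite{AKS}. The exchange inequality of \cite{LO} comes from a replica expansion of a Gibbs measure, and no such measure is available here. We use instead a degeneration of the satisfying subspace to a span of basis vectors, a standard device in the theory of Gr\"obner bases \cite[Chapter 15]{Eis}. After degeneration, a constraint removes configurations of high weight, and we compare its effect with one downward step of a random walk on the weights. The walk must be concentrated well enough to beat a factor $2^n$. We arrange this by giving the qubits weights on three different scales.

We also refine the argument of \cite{AKS} to replace the constant $1/(12\ee)$ by $1/\ee$, the value suggested by the local lemma. Our two bounds then differ by a factor $\ee\pi^2/4<6.8$. We do not determine the exact constant, and we do not prove that a sharp threshold exists for fixed $k$.

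\section{Model}

Let $V=\{1,\dots,n\}$ and $\Sigma_n=\{0,1\}^V$. The state space $\Hcal=(\CC^2)^{\otimes V}$ has the basis $(\ket x)_{x\in\Sigma_n}$. A \emph{support} is a tuple $I=(v_1,\dots,v_k)\in V^k$. It is \emph{proper} if its entries are distinct. We write $x_I=(x_{v_1},\dots,x_{v_k})$.

For a proper support $I$ and a function $\varphi:\{0,1\}^k\to\CC$, define the linear map
\[
Q_{I,\varphi}:\Hcal\to(\CC^2)^{\otimes (V\setminus I)},\qquad
Q_{I,\varphi}\ket x=\varphi(x_I)\ket{x_{V\setminus I}} .
\]
If $\varphi$ is a unit vector, $Q_{I,\varphi}^*Q_{I,\varphi}$ is a rank-one projector on the qubits of $I$, tensored with the identity. We call the pair $(I,\varphi)$ a \emph{clause}. For an improper support we set $Q_{I,\varphi}=0$.

An instance is a list of clauses $(I_i,\varphi_i)_{i\le m}$. It is \emph{satisfiable} if $\bigcap_i\ker Q_{I_i,\varphi_i}\ne\{0\}$. For a list of supports $\bI=(I_1,\dots,I_m)$, let
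\begin{equation}\label{eq:defD}
D(\bI)=\min_{\varphi_1,\dots,\varphi_m}\dim\bigcap_{i=1}^m\ker Q_{I_i,\varphi_i}.
\end{equation}
In our random instances, the $\varphi_i$ are independent and uniform on the unit sphere. The minimum in \eqref{eq:defD} is then attained almost surely, as observed in \cite{LMSS}. Indeed, a minor of the stacked matrix $(Q_{I_i,\varphi_i})_i$ that is not identically zero is almost surely nonzero at a Gaussian point, and rescaling $\varphi_i$ does not change the kernel. The instance is therefore almost surely satisfiable exactly when $D(\bI)\ge1$.

We consider two laws for the supports.
\begin{itemize}
\item In the \emph{uniform model} of density $\alpha$, there are $m=\lfloor\alpha n\rfloor$ independent, uniformly distributed proper supports.
\item In the \emph{$d$-regular model}, $k$ divides $nd$ and each qubit has $d$ half-edges. The $nd$ half-edges are put in uniformly random order and cut into consecutive blocks of length $k$. The qubits of each block form a support.
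\end{itemize}
The parameters $k,\alpha,d$ are fixed as $n\to\infty$. We write $o_k(1)$ for a quantity that depends only on $k$ and tends to $0$ as $k\to\infty$. Euler's number is denoted by $\ee$.

\section{Main Results}

\subsection{The Satisfiability Threshold}

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $k_0$ such that the following holds in the uniform model for every $k\ge k_0$.
\begin{enumerate}
\item[(i)] If $\alpha\le(1/\ee-\eps)\,2^k/k^2$, the instance is satisfiable with probability tending to $1$.
\item[(ii)] If $\alpha\ge(\pi^2/4+\eps)\,2^k/k^2$, the instance is satisfiable with probability at most $\ee^{-n}$ for all large $n$.
\end{enumerate}
\end{theorem}

By \cite{AKS}, every instance in which each qubit lies in at most $2^k/(\ee k)$ clauses is satisfiable. The next theorem shows that a typical regular instance does better by at most a constant factor.

\begin{theorem}\label{thm:regular}
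For every $\eps>0$ there is $k_0$ such that, for $k\ge k_0$ and $d\ge(\pi^2/4+\eps)\,2^k/k$, the $d$-regular instance is satisfiable with probability tending to $0$.
\end{theorem}

\subsection{A General Weighted Bound}

Both upper bounds come from a comparison that holds for all $k$ and $n$. Give each qubit $v$ a positive integer weight $c_v$, and set
\[
W(x)=\sum_{v\in V}c_vx_v,\qquad M=\sum_{v\in V}c_v .
\]
A \emph{pattern system} assigns to each support $I=(v_1,\dots,v_k)$ a set $\Ccal_I\subset\{0,1\}^k$ on which the map $z\mapsto\sum_j c_{v_j}z_j$ is injective. We require $\Ccal_I=\emptyset$ when $I$ is improper.

\begin{theorem}\label{thm:general}
Fix weights, a pattern system and a function $q:\{0,\dots,M\}\to(0,1]$. Let $\bI=(I_1,\dots,I_m)$ be random supports such that, almost surely, for all $i\le m$ and $x\in\Sigma_n$,
\begin{equation}\label{eq:hyp}
\PP\left(x_{I_i}\in\Ccal_{I_i}\mid I_1,\dots,I_{i-1}\right)\ge q(W(x)).
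\end{equation}
Let $T$ be a sum of independent geometric variables on $\{1,2,\dots\}$ with parameters $q(0),\dots,q(M)$. Put $\tau=\EE T=\sum_{\ell}1/q(\ell)$ and $q_*=\min_\ell q(\ell)$. Then, for every $\eta\in(0,1)$,
\begin{equation}\label{eq:general}
\EE D(\bI)\le 2^n\,\PP(T>m)\le 2^n\exp\left(-\eta q_*\Big(m-\frac{\tau}{1-\eta}\Big)\right).
\end{equation}
\end{theorem}

{\bf Application with unit weights:}\\
This example is not used in the proofs, but it explains the constant $\pi^2/4$ and our later choice of weights. Take $c_v=1$, and let $\Ccal_I$ consist of the $k+1$ words $1^j0^{k-j}$. In the uniform model, one may take $q(\ell)=P_k(\ell/n)$ up to an error that vanishes with $n$, where
\begin{equation}\label{eq:defP}
P_r(w)=\sum_{j=0}^r w^j(1-w)^{r-j}.
\end{equation}
By Lemma \ref{lem:poly} below, $\tau$ is then close to $(\pi^2/4)\,n2^k/k^2$. However, $q_*$ is only about $k2^{-k}$, so \eqref{eq:general} beats the factor $2^n$ only when $m$ is of order $n2^k/k$. In Section \ref{sec:weights} we split each level into about $k^{3/2}$ levels, each of which is crossed about $k^{3/2}$ times faster. This keeps $\tau$ almost unchanged and makes $q_*$ large enough.

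\section{Proof of Theorem \ref{thm:general}}

The proof has three steps. In Section \ref{sec:degen} we allow the clauses to act on an arbitrary subspace, and we show that a clause can be replaced by an operation on subsets of $\Sigma_n$. In Section \ref{sec:step} we compare this operation with one step of a random walk. In Section \ref{sec:walk} we interpolate between $m$ clauses and $m$ steps of the walk.

\subsection{Extension of the Model and Degeneration}\label{sec:degen}

For a subspace $S\subset\Hcal$ and a list of supports $\bI$, let
\[
D(S;\bI)=\min_{\varphi_1,\dots,\varphi_m}\dim\Big(S\cap\bigcap_{i=1}^m\ker Q_{I_i,\varphi_i}\Big).
\]
Thus $D(\bI)=D(\Hcal;\bI)$, and $D(S;\bI)=\dim S$ if the list is empty. For $L\subset\Sigma_n$, let $\Hcal_L$ be the span of the vectors $\ket x$ with $x\in L$.

To break ties between weights, put $\omega_v=2^nc_v+2^{v-1}$ and $\omega(x)=\sum_v\omega_vx_v$. The function $\omega$ is injective on $\Sigma_n$, and $W(x)<W(x')$ implies $\omega(x)<\omega(x')$.

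Let $I$ be a proper support. Partition $L$ into \emph{fibers}, two configurations being in the same fiber when they agree outside $I$. The \emph{top} of a fiber is its element with the largest value of $\omega$. It also has the largest value of $W$ in that fiber. Let $R_IL$ be the set obtained from $L$ by deleting the top of every fiber. For an improper support, let $R_IL=L$.

\begin{lemma}\label{lem:degen}
For every $L\subset\Sigma_n$, every support $I$ and every list of supports $\bI'$,
\[
D\big(\Hcal_L;(I,\bI')\big)\le D\big(\Hcal_{R_IL};\bI'\big).
\]
\end{lemma}

\begin{proof}
We may assume that $I$ is proper. Choose the constant function $\varphi\equiv1$ for the first clause, and let $S=\Hcal_L\cap\ker Q_{I,1}$. Then
\[
D(\Hcal_L;(I,\bI'))\le D(S;\bI').
\]
A vector of $\Hcal_L$ lies in $S$ exactly when its coordinates sum to zero on every fiber. Writing $x^*$ for the top of the fiber of $x$, the vectors $\ket x-\ket{x^*}$ with $x\in R_IL$ form a basis of $S$.

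For $s>0$, define $A_s\ket x=s^{\omega(x)}\ket x$. This is a tensor product of invertible diagonal matrices, one for each qubit. For a proper support $J=(u_1,\dots,u_k)$ we have
\[
Q_{J,\varphi}A_s=A'_s\,Q_{J,\varphi'},\qquad \varphi'(z)=s^{\sum_j\omega_{u_j}z_j}\varphi(z),
\]
where $A_s'$ is invertible. Since $\varphi\mapsto\varphi'$ is a bijection, $D(A_sS;\bI')=D(S;\bI')$.

The space $A_sS$ has the basis
\[
\psi_x(s)=\ket x-s^{\omega(x^*)-\omega(x)}\ket{x^*},\qquad x\in R_IL .
\]
The exponents are positive, so $\psi_x(s)\to\ket x$ as $s\to0$. Fix clauses on $\bI'$ that attain $D(\Hcal_{R_IL};\bI')$, and let $Q$ be the stacked map of these clauses. The rank of a matrix is lower semicontinuous. For small $s>0$, the family $(Q\psi_x(s))_{x\in R_IL}$ therefore has rank at least that of $(Q\ket x)_{x\in R_IL}$. Both $A_sS$ and $\Hcal_{R_IL}$ have dimension $|R_IL|$, so $D(A_sS;\bI')\le D(\Hcal_{R_IL};\bI')$.
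\end{proof}

Define $L_0=\Sigma_n$ and $L_i=R_{I_i}L_{i-1}$. Applying Lemma \ref{lem:degen} $m$ times gives
\begin{equation}\label{eq:DL}
D(\bI)\le|L_m| .
\end{equation}

\subsection{The Exchange Inequality}\label{sec:step}

\begin{proposition}[One clause against one step]\label{prop:step}
Let $G:\{-1,0,\dots,M\}\to[0,\infty)$ be nondecreasing, with $G(-1)=0$. Let $I$ be a random support such that $\PP(x_I\in\Ccal_I)\ge q(W(x))$ for all $x\in\Sigma_n$. Then, for every fixed $L\subset\Sigma_n$,
\[
\EE\sum_{x\in R_IL}G(W(x))\le\sum_{x\in L}\widetilde G(W(x)),
\]
where $\widetilde G(\ell)=(1-q(\ell))G(\ell)+q(\ell)G(\ell-1)$.
\end{proposition}

\begin{proof}
Put $\Delta(\ell)=G(\ell)-G(\ell-1)\ge0$. Fix a proper $I$ and a fiber $F$ of $L$ with top $x^*$. The configurations $x\in F$ with $x_I\in\Ccal_I$ agree outside $I$. By the definition of a pattern system, their weights are distinct. These weights lie in $\{0,\dots,W(x^*)\}$, so
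\[
\sum_{x\in F}\ind\{x_I\in\Ccal_I\}\,\Delta(W(x))\le\sum_{\ell=0}^{W(x^*)}\Delta(\ell)=G(W(x^*)).
\]
Summing over the fibers gives
\[
\sum_{x\in R_IL}G(W(x))\le\sum_{x\in L}\Big(G(W(x))-\ind\{x_I\in\Ccal_I\}\,\Delta(W(x))\Big).
\]
This also holds for improper $I$, since then $\Ccal_I=\emptyset$. Take expectations and use $\Delta\ge0$.
\end{proof}

\subsection{Interpolation along the Walk}\label{sec:walk}

Consider the Markov chain on $\{-1,0,\dots,M\}$ that moves from $\ell\ge0$ to $\ell-1$ with probability $q(\ell)$ and otherwise stays in place. The state $-1$ is absorbing. Let $G_j(\ell)$ be the probability that the chain started at $\ell$ is not absorbed after $j$ steps.

The absorption time from $\ell$ is a sum of independent geometric variables with parameters $q(0),\dots,q(\ell)$. Hence $G_j$ is nondecreasing, $G_j(-1)=0$ and $G_m(M)=\PP(T>m)$. The Markov property gives $G_{j+1}=\widetilde G_j$ on $\{0,\dots,M\}$.

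The interpolating system at time $i$ has $i$ clauses and $m-i$ steps of the walk. Its value is
\[
\Phi_i=\EE\sum_{x\in L_i}G_{m-i}(W(x)),\qquad 0\le i\le m .
\]
The set $L_i$ is determined by $I_1,\dots,I_i$. Condition on these supports and apply Proposition \ref{prop:step} with $G=G_{m-i-1}$, which is allowed by \eqref{eq:hyp}. We obtain $\Phi_{i+1}\le\Phi_i$.

At one end, $\Phi_m=\EE|L_m|$. At the other end there are no clauses and the sum runs over all of $\Sigma_n$, so $\Phi_0\le2^nG_m(M)$. Together with \eqref{eq:DL}, this proves the first inequality in \eqref{eq:general}.

For the second, put $u=\eta q_*$. A geometric variable $X$ with parameter $p>u$ satisfies $\EE(1-u)^{-X}=(1-u/p)^{-1}$. Since $u/q(\ell)\le\eta$, Markov's inequality gives
\[
\PP(T>m)\le(1-u)^m\prod_{\ell=0}^M\Big(1-\frac u{q(\ell)}\Big)^{-1}
\le\exp\Big(-um+\frac{u\tau}{1-\eta}\Big).
\]
Theorem \ref{thm:general} is proved. \qed

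\section{The Upper Bounds}\label{sec:weights}

We treat the two models together. A law on $V^k$ is \emph{$\eta$-spread} if it gives mass at least $(1-\eta)n^{-k}$ to all but at most $4^{-k}n^k$ supports. A random list of supports is $\eta$-spread if, almost surely, the conditional law of each support given the previous ones is $\eta$-spread.

\begin{proposition}\label{prop:spread}
For every $\eps>0$ there are $\eta>0$ and $k_0$ such that the following holds for $k\ge k_0$ and all large $n$. If $\bI$ is an $\eta$-spread list of $m\ge(\pi^2/4+\eps)\,n2^k/k^2$ supports, then $\EE D(\bI)\le\ee^{-n}$.
\end{proposition}

Throughout this section, $k$ is first taken large, and then $n$ is taken large depending on $k$.

\subsection{Weights on Three Scales}

We begin with the polynomials \eqref{eq:defP}. Summing the geometric series gives, for $y=2w-1$,
\begin{equation}\label{eq:Pg}
P_r(w)=(r+1)2^{-r}g_r(y),
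\end{equation}
where
\[
g_r(y)=\frac12\int_{-1}^1(1+ty)^r\,dt=\sum_{i\ge0}\binom r{2i}\frac{y^{2i}}{2i+1}.
\]

\begin{lemma}\label{lem:poly}
The functions $g_r$ have the following properties.
\begin{enumerate}
\item[(a)] $g_r(y)$ is even in $y$, nondecreasing in $r$ and in $|y|$, and at least $1+r(r-1)y^2/6$.
\item[(b)] $0\le g_r'\le r g_r$ on $[0,1]$.
\item[(c)] $r\int_0^1 dy/g_r(y)\to\pi^2/4$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is read off the series. For (b), differentiate under the integral and use $|t|\le1$ and $1+ty\ge0$. This gives $g_r'\le rg_{r-1}\le rg_r$.

For (c), substitute $y=u/r$. The integral formula shows that $g_r(u/r)\to\sinh(u)/u$, and (a) gives $g_r(u/r)\ge1+u^2/12$ for $r\ge2$. By dominated convergence, the limit is
\[
\int_0^\infty\frac{u\,du}{\sinh u}=2\sum_{j\ge0}\frac1{(2j+1)^2}=\frac{\pi^2}4 .\qedhere
\]
\end{proof}

Put
\[
b=\lceil k^{3/4}\rceil,\qquad \beta=b-2b^{2/3},\qquad K=k-2b .
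\]
Partition $V$ into $V_0,V_1,V_2$ with $|V_1|=|V_2|=\lfloor\beta n/k\rfloor$. For large $k$ we have $|V_0|\ge n/2$. The weights are
\[
c_v=b^2\ \text{ on }V_0,\qquad c_v=b\ \text{ on }V_1,\qquad c_v=1\ \text{ on }V_2 .
\]

For a support $I$, let $k_a$ be the number of its entries in $V_a$. Call $I$ \emph{typical} if $|k_a-\beta|\le b^{2/3}$ for $a=1,2$. In that case
\begin{equation}\label{eq:typical}
k_0\ge K,\qquad b-3b^{2/3}\le k_1,k_2\le b-1 .
\end{equation}
(In \eqref{eq:typical} and in the next proof, $k_0$ denotes this count.) Call $z\in\{0,1\}^k$ \emph{sorted} for $I$ if, for each $a\in\{0,1,2\}$, the subword of $z$ at the positions with entries in $V_a$ has the form $1^{j_a}0^{k_a-j_a}$.

Let $\Ccal_I$ be the set of sorted words if $I$ is proper and typical, and let $\Ccal_I=\emptyset$ otherwise. A sorted word has weight $j_0b^2+j_1b+j_2$ with $j_1,j_2\le b-1$, and this number determines the word. We have therefore defined a pattern system.

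For $0\le\ell\le M$, set
\[
Y(\ell)=\min\left\{1,\frac{|2\ell-M|}{b^2|V_0|}\right\}.
\]

\begin{lemma}\label{lem:rate}
Let $I$ be uniform on $V^k$. For large $k$, all large $n$ and every $x\in\Sigma_n$,
\[
\PP(x_I\in\Ccal_I)\ge(1-o_k(1))\,kb^2\,2^{-k}\,g_K\big(Y(W(x))\big).
\]
\end{lemma}

\begin{proof}
Let $w_a$ be the fraction of ones of $x$ in $V_a$, and let $y_a=2w_a-1$. Condition on the parts $V_a$ in which the entries of $I$ fall. The letters of $x_I$ are then independent, and $x_I$ is sorted with probability $\prod_{a}P_{k_a}(w_a)$.

The counts $k_1,k_2$ are binomial, with mean $\beta+O(k/n)$ and variance at most $b$. By Chebyshev's inequality, $I$ is typical with probability $1-O(b^{-1/3})$. It is improper with probability at most $k^2/n$. Put $K_1=\lfloor b/2\rfloor$. Using \eqref{eq:Pg}, \eqref{eq:typical}, Lemma \ref{lem:poly}(a) and $k_0+k_1+k_2=k$, we get
\begin{equation}\label{eq:rate1}
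\PP(x_I\in\Ccal_I)\ge(1-o_k(1))\,kb^2\,2^{-k}\,g_K(y_0)\,g_{K_1}(y_1)-\frac{k^2}n .
\end{equation}

It remains to replace $y_0$ by a function of $W(x)$. We have
\begin{equation}\label{eq:WY}
\frac{2W(x)-M}{b^2|V_0|}=y_0+\frac{|V_1|}{b|V_0|}\,y_1+\frac{|V_2|}{b^2|V_0|}\,y_2 .
\end{equation}
The coefficients of $y_1$ and $y_2$ are at most $2/k$ and $2/(kb)$. Hence
\[
|y_0|\ge Y(W(x))-\frac2k\Big(|y_1|+\frac1b\Big),
\]
and Lemma \ref{lem:poly}(b) yields
\[
g_K(y_0)\ge g_K\big(Y(W(x))\big)\exp(-2|y_1|-2/b).
\]
If $|y_1|\le b^{-1/2}$, the exponential factor is $1-o_k(1)$. If $|y_1|>b^{-1/2}$, it is at least $\ee^{-4}$, while $g_{K_1}(y_1)\ge K_1(K_1-1)/(6b)\ge\ee^4$ for large $k$. In both cases,
\[
g_K(y_0)\,g_{K_1}(y_1)\ge(1-o_k(1))\,g_K\big(Y(W(x))\big).
\]
Insert this in \eqref{eq:rate1}. Since $g_K\ge1$, the term $k^2/n$ is absorbed for large $n$.
\end{proof}

\subsection{Asymptotics of the Absorption Time}

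\begin{proof}[Proof of Proposition \ref{prop:spread}]
Choose $\eta\in(0,1/2)$ so small that
\begin{equation}\label{eq:eta}
\frac{\pi^2/4+\eta}{(1-2\eta)(1-\eta)}\le\frac{\pi^2}4+\frac\eps2 ,
\end{equation}
and define
\[
q(\ell)=(1-2\eta)\,kb^2\,2^{-k}\,g_K(Y(\ell)).
\]
Since $g_K(1)=2^K/(K+1)$, we have $q(\ell)\le kb^24^{-b}\le1$ for large $k$.

An event of probability $p$ under the uniform law on $V^k$ has probability at least $(1-\eta)(p-4^{-k})$ under an $\eta$-spread law. By Lemma \ref{lem:rate}, condition \eqref{eq:hyp} therefore holds for large $k$ and large $n$.

As $\ell$ runs from $0$ to $M$, the number $(2\ell-M)/(b^2|V_0|)$ runs through a grid of mesh $2/(b^2|V_0|)$. By \eqref{eq:WY}, this grid lies in $[-1-4/k,\,1+4/k]$. Viewing $\tau=\sum_\ell1/q(\ell)$ as a Riemann sum and using $|V_0|\le n$, we find
\[
\limsup_{n\to\infty}\frac\tau n\le\frac{2^k}{(1-2\eta)k}\left(\int_0^1\frac{dy}{g_K(y)}+\frac4{k\,g_K(1)}\right).
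\]
By Lemma \ref{lem:poly}(c) and $K/k\to1$, the bracket equals $(\pi^2/4+o_k(1))/k$. Together with \eqref{eq:eta}, this gives, for large $k$ and large $n$,
\[
m-\frac\tau{1-\eta}\ge\frac\eps2\cdot\frac{n2^k}{k^2}.
\]
Moreover, $q_*\ge(1-2\eta)kb^22^{-k}$ and $b^2\ge k^{3/2}$. Theorem \ref{thm:general} now gives
\[
\EE D(\bI)\le2^n\exp\Big(-\tfrac12\,\eps\eta(1-2\eta)\sqrt k\;n\Big),
\]
which is at most $\ee^{-n}$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
A uniform proper support is $\eta$-spread for every $\eta>0$ as soon as $k^2/n\le4^{-k}$. Apply Proposition \ref{prop:spread} with $\eps/2$ in place of $\eps$, and use $\PP(D(\bI)\ge1)\le\EE D(\bI)$.
\end{proof}

\subsection{Prescribed Degrees}

As in \cite{LO}, we expose the configuration model one hyperedge at a time, and we stop if the unused half-edges become atypical.

\begin{proof}[Proof of Theorem \ref{thm:regular}]
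We may assume $\eps\le1$. Let $\eta$ be given by Proposition \ref{prop:spread} for $\eps/2$. Adding clauses cannot increase $D$, so we keep only the first
\[
m=\left\lceil(\pi^2/4+\eps/2)\,n2^k/k^2\right\rceil
\]
supports. After $i\le m$ of them, the number of unused half-edges is $\chi=nd-ki$, and $\chi\ge\eps nd/8$ for large $n$.

The number $r_v$ of unused half-edges at $v$ is hypergeometric with mean $\chi/n$. Call $v$ \emph{depleted} if $r_v<(1-\eta/(2k))\chi/n$. By the Chernoff bound \cite[Chapter 2]{JLR}, for large $k$ this has probability at most
\[
\exp\Big(-\frac{\eta^2\eps d}{64k^2}\Big)\le\frac{4^{-k}}{4k}.
\]
Call the time $i$ \emph{balanced} if at most $4^{-k}n/(2k)$ qubits are depleted. Exchanging two half-edges in the random order changes the number of depleted qubits by at most $2$. By the bounded differences inequality for random permutations \cite{McD}, each time fails to be balanced with probability exponentially small in $n$. So all times $i\le m$ are balanced with probability tending to $1$.

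At a balanced time, a given proper support with no depleted entry comes next with probability at least
\[
\prod_{j=1}^k\frac{r_{v_j}}{\chi}\ge\Big(1-\frac\eta{2k}\Big)^kn^{-k}\ge(1-\eta)n^{-k}.
\]
The other supports number at most $(4^{-k}/2+k^2/n)n^k\le4^{-k}n^k$. The conditional law of the next support is thus $\eta$-spread.

Let $\bI'$ agree with $\bI=(I_1,\dots,I_m)$ up to the first unbalanced time, and continue it with independent uniform proper supports. Then $\bI'$ is $\eta$-spread, and $\PP(D(\bI)\ge1)\le\PP(\bI\ne\bI')+\EE D(\bI')\to0$.
\end{proof}

\section{The Lower Bound}

This section proves Theorem \ref{thm:main}(i). The strategy is that of \cite{AKS}: put the qubits of high degree in a product state, and apply the local lemma to the others. The only change is that we enlarge the first set until it has almost no effect on the second. We use the asymmetric quantum local lemma in the following form.

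\begin{lemma}[Ambainis, Kempe and Sattath \cite{AKS}]\label{lem:QLLL}
Let $(\Pi_i)$ be finitely many orthogonal projectors, each acting on a set of qubits. Let $p_i$ be the rank of $\Pi_i$ on these qubits divided by the dimension of their state space. Write $i\sim j$ if $i\ne j$ and the two sets of qubits meet. If there are $y_i\in[0,1)$ with $p_i\le y_i\prod_{j\sim i}(1-y_j)$ for all $i$, then the $\Pi_i$ have a common nonzero null vector.
\end{lemma}

By monotonicity, we may assume that $\eps<1/\ee$ and $\alpha=(1/\ee-\eps)2^k/k^2$. Put $\delta=(2\ee\alpha2^kk^{5/4})^{-4}$, so that $2^{-9k}\le\delta\le1/k$ for large $k$. Let $B$ be the set of qubits that lie in more than $(1+\eps)k\alpha$ clauses.

\begin{lemma}\label{lem:sparse}
For large $k$, the following hold with probability tending to $1$.
\begin{enumerate}
\item[(a)] $|B|\le\delta n/10$.
\item[(b)] For $1\le t\le\delta n$, any $t$ clauses cover more than $(k-5/4)t$ qubits.
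\end{enumerate}
\end{lemma}

\begin{proof}
The Chernoff bound gives $\EE|B|\le n\exp(-\eps^2k\alpha/3)\le\delta n/20$ for large $k$. Changing one support changes $|B|$ by at most $2k$. So (a) follows from the bounded differences inequality.

For (b), expose the $kt$ entries of $t$ given supports in order. Each entry repeats an earlier one with conditional probability at most $kt/n$, and a violation of (b) requires at least $5t/4$ repetitions. The probability that (b) fails is therefore at most
\[
\sum_{1\le t\le\delta n}\binom mt2^{kt}\Big(\frac{kt}n\Big)^{5t/4}
\le\sum_{1\le t\le\delta n}\Big(\ee\alpha2^kk^{5/4}(t/n)^{1/4}\Big)^t .
\]
The $t$-th term on the right is at most $2^{-t}$, and it tends to $0$ for fixed $t$. The sum tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Assume (a) and (b). We show that the instance is satisfiable for every choice of the $\varphi_i$. Start with $U=B$. To \emph{absorb} a clause is to add all its qubits to $U$. Apply the following rules as long as possible.
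\begin{itemize}
\item If a clause not yet absorbed has at least two qubits in $U$, absorb it.
\item If a qubit outside $U$ lies in two clauses that meet $U$, absorb both.
\end{itemize}
The first rule adds at most $k-2$ qubits and the second at most $2k-3$. After $t$ clauses have been absorbed, $|U|\le|B|+(k-3/2)t$. If $t$ ever reached $\max\{1,4|B|\}$, then at the first such moment we would have $t\le4|B|+2\le\delta n$ and $|U|\le(k-5/4)t$, contradicting (b). The process therefore stops with $t\le\delta n$.

By (b), any $t'\ge1$ absorbed clauses cover more than $kt'/2$ qubits, so one of these qubits lies in exactly one of them. We can thus order the absorbed clauses so that each contains a qubit that is in no earlier one. Go through them in this order. For each clause, fix arbitrary states on its unassigned qubits other than this new qubit. The clause becomes one linear equation on $\CC^2$, and we give the new qubit a nonzero solution. Fix any remaining qubits of $U$ arbitrarily. This gives a product state on $U$ that satisfies all absorbed clauses.

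Every other clause has at most one qubit in $U$. If it has none, its relative rank is $p_i=2^{-k}$. If it has one, contracting with the state of that qubit leaves a constraint of rank at most one on $k-1$ qubits, so $p_i\le2^{1-k}$. A qubit outside $U$ lies in at most $(1+\eps)k\alpha$ clauses, and at most one of them is of the second kind. Take $y_i=\ee p_i$. Then
\[
\sum_{j\sim i}y_j\le k\,\ee\,2^{-k}\big((1+\eps)k\alpha+1\big)
=(1+\eps)(1-\ee\eps)+\ee k2^{-k}\le1-\frac\eps2
\]
for large $k$. Since $\max_jy_j\le\ee2^{1-k}$, it follows that $\prod_{j\sim i}(1-y_j)\ge1/\ee$ for large $k$. Lemma \ref{lem:QLLL} provides a nonzero state on $V\setminus U$ that satisfies these constraints. Its tensor product with the state on $U$ satisfies the whole instance.
\end{proof}

\end{document}
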